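\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\z}{\zeta}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\I}{\infty}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\ti}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title[KdV systems with bounded initial data]{Global well-posedness of Hamiltonian KdV systems with bounded and quasi periodic initial data}
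\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Hamiltonian system of Korteweg-de Vries equations with quadratic nonlinearity and positive definite dispersion has a unique global solution for all initial data in $W^{4,\I}(\R)$. No decay or smallness is required. The result covers the Gear-Grimshaw and Majda-Biello systems, which can have three wave resonances at arbitrarily high frequencies. Smooth quasi periodic data give smooth quasi periodic solutions for every frequency vector. The proof does not use integrability. It rests on a bilinear estimate on space-time boxes whose size depends on the frequency.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the initial value problem
\begin{equation}\label{KDV}
u_t+Du_{xxx}+(\nabla F(u))_x=0,\qquad u(0)=u_0,
\end{equation}
for $u:\R\times\R\to\R^n$, under the following assumption:
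\begin{itemize}
\item[(A)] $D$ is a real symmetric positive definite matrix, and $F$ is a real polynomial of degree at most three.
\end{itemize}
The case $n=1$ is the KdV equation. The choice $D=\mathrm{diag}(1,\alpha)$, $\alpha>0$, $F=u_1u_2^2/2$ gives the Majda-Biello system \cite{MB} for equatorial Rossby waves. The Gear-Grimshaw system \cite{GG} for internal waves,
\begin{align*}
v_t+v_{xxx}+a_3w_{xxx}+vv_x+a_1ww_x+a_2(vw)_x&=0,\\
b_1w_t+w_{xxx}+b_2a_3v_{xxx}+ww_x+b_2a_2vv_x+b_2a_1(vw)_x+rw_x&=0,
\end{align*}
with $b_1,b_2>0$, takes the form \eqref{KDV} for $u=(\sqrt{b_2}\,v,\sqrt{b_1}\,w)$. It satisfies (A) exactly when $a_3^2b_2<1$. We ask whether solutions exist for all time when $u_0$ is smooth and bounded but neither decaying nor periodic, for example when its components are sums of cosines with incommensurable periods.

We begin with what is known for decaying or periodic data. In \cite{BPST}, Bona, Ponce, Saut and Tom proved that the Gear-Grimshaw system is globally well-posed in $H^1(\R)$ when $a_3^2b_2<1$. In \cite{Oh}, Oh found that the Majda-Biello system with $0<\alpha<1$ has resonances which are absent for KdV, and that the periodic problem depends on Diophantine properties of $\alpha$. For general systems of two equations, see Yang and Zhang \cite{YZ1}, \cite{YZ2}. Global results in these settings come from the conserved mass and energy. Both are infinite for the data considered here.

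For scalar equations without decay, local results were obtained by Zhao \cite{Zh} for bounded data and by Schippa \cite{Sc} for quasi periodic data; see also the references there. In \cite{DG}, Damanik and Goldstein solved KdV globally for small analytic quasi periodic data with Diophantine frequencies. In \cite{CKV}, Chapouto, Killip and Vi\c{s}an proved that bounded solutions of KdV are unique and that rough solutions can lose almost periodicity in $x$. Kotani \cite{Ko} constructed a global KdV flow which admits smooth almost periodic data. For its extensions, including a result of Zhang for data with sufficiently many bounded derivatives, see \cite{KKZ}. The recent paper \cite{New} proves global well-posedness of KdV for $W^{72,\I}$ data and for smooth quasi periodic data. Global results for large bounded data are also known for the cubic Schr\"odinger equation (\cite{KWXZ}, \cite{Kl}) and the Benjamin-Ono equation (\cite{Wa}). All these global results depend on complete integrability. Without it, Dodson, Soffer and Spencer \cite{DSS} treated Schr\"odinger equations on the lattice or with a regularized nonlinearity. We know of no global result for general bounded or quasi periodic data for the two systems above.

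By a solution we mean a function in $C(\R;L^\I)\cap L^\I_{loc}(\R;W^{2,\I})$ which satisfies \eqref{KDV} in the sense of distributions. Our result is the following.

\begin{thm}\label{main}
Assume {\upshape(A)}. Let $s\ge3$ be an integer and $u_0\in W^{s+1,\I}(\R;\R^n)$. Then \eqref{KDV} has a unique global solution, and
\begin{equation}\label{growth}
\|u(t)\|_{W^{s-1,\I}}\le\exp(Ce^{C|t|}),\qquad t\in\R,
\end{equation}
where $C$ depends only on $D$, $F$, $s$ and a bound for $\|u_0\|_{W^{s+1,\I}}$. For data in a bounded subset of $W^{4,\I}$ and $T>0$, we have
\begin{equation}\label{holder}
\sup_{|t|\le T}\|u(t)-\ti u(t)\|_{L^\I}\le C_T\|u_0-\ti u_0\|_{L^\I}^{2/5}.
\end{equation}
\end{thm}

\begin{cor}\label{cor}
Assume {\upshape(A)}.

{\upshape(i)} If $u_0\in W^{4,\I}$ is Bohr almost periodic, then so is $u(t)$ for every $t$.

{\upshape(ii)} Let $d\ge1$, $\omega\in\R^d$, $\Phi_0\in C^\I(\T^d;\R^n)$ and $u_0(x)=\Phi_0(\omega x)$. Then $u(t,x)=\Phi(t,\omega x)$ for some $\Phi\in C^\I(\R\times\T^d;\R^n)$.
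\end{cor}

\begin{rem}
No arithmetic condition is imposed on $\omega$ or on the eigenvalues of $D$. Negative definite $D$ reduces to (A) by $x\mapsto-x$. We do not treat indefinite $D$, and we do not claim that the number of derivatives or the rate in \eqref{growth} is optimal.
\end{rem}

Let us explain the idea. A wave of frequency $\la$ crosses a distance of order $\la^2$ in unit time. An interval of this length contains energy of order $\la^2$. The most that the energy can give is therefore an $O(1)$ bound for the $L^2$ norm of the wave on that interval. For a system, three waves of frequency comparable to $\la$ can be resonant, and no normal form removes their interaction. If two of them have different velocities, a bilinear estimate gains $\la^{-1}$, which only compensates for the derivative in the nonlinearity. Thus the interaction does not become weaker at high frequency. We show that it still needs a time bounded below, uniformly in $\la$, to raise the frequency by a fixed factor. This prevents a cascade to infinite frequency in finite time.

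Three further points need care. The energy is not positive, so we must limit the concentration of mass. The low frequency part of $u$ can be large in $L^\I$. Finally, for some $D$ (such as $\alpha=4$ above) three resonant waves can have the same velocity. These points are handled in Lemmas \ref{energy}, \ref{NF1} and \ref{NF2}, respectively. The outcome is the following a priori estimate, in which no $L^2(\R)$ based norm of the data appears.

\begin{prop}\label{apriori}
Assume {\upshape(A)}. Let $s\ge3$ be an integer and $u_0\in H^\I(\R;\R^n)$. Then \eqref{KDV} has a solution in $C(\R;H^\I)$, and it satisfies \eqref{growth}.
\end{prop}

Several of our tools are known. The comparison of local energy with the largest velocity goes back to work on infinite particle systems, such as \cite{FD}. Normal forms are due to Shatah \cite{Sh}. Frequency dependent time intervals appear in \cite{KT} and \cite{IKT}, though ours shrink at low rather than high frequency. We derive bilinear estimates from an interaction functional, as in Planchon and Vega \cite{PV}, and we correct densities and fluxes in the manner of Ifrim and Tataru \cite{IT}. Lemma \ref{stab} is close to the spatial comparison argument in \cite{Wa}.

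We close with notation. We may assume $F(0)=0$ and $\nabla F(0)=0$, so that
\[
\nabla F(u)=Lu+\tfrac12S(u)u,\qquad \cN:=(\nabla F(u))_x.
\]
Here $L$ is a symmetric matrix and $S(u)v\cdot w$ is a symmetric trilinear form. The dot product is extended bilinearly to $\C^n$. Let $d_j$ be the distinct eigenvalues of $D$, let $\pi_j$ be the spectral projections, and put $m_j=d_j^{-1/2}$. With $\LR x=(1+x^2)^{1/2}$, we set
\[
\|w\|_{[R]}=\sup_{x_0}\|w\|_{L^2(x_0,x_0+R)},\qquad \phi_R(x)=\LR{(x-x_0)/R}^{-2}.
\]
Then $\|w\|_{[R]}^2\sim\sup_{x_0}\int\phi_R|w|^2$ and $|\p_x^k\phi_R|\lec R^{-k}\phi_R$. Convolution with an $L^1$ kernel is bounded in $\|\cdot\|_{[R]}$.

Section 2 contains preliminary lemmas. The bilinear estimate is proved in Section 3. In Section 4 we deduce Proposition \ref{apriori}, Theorem \ref{main} and Corollary \ref{cor}.

\section{Preliminary lemmas}

We decompose $u$ according to the group velocity. Let $0<\ka<1$ and $\La=\{e^{\ka k}:k\in\Z\}$. The letters $\la,\mu,\nu,N$ always denote elements of $\La$, and $\dist(\la,\nu)=\ka^{-1}|\log(\la/\nu)|$. Take a smooth even function $\chi$ with $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $(-e^\ka,e^\ka)$. Put
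\[
q_\la(\z)=\mathbf 1_{\z>0}\big(\chi(\z/\la)-\chi(e^\ka\z/\la)\big).
\]
Let $P_{\le\la}$ and $Q_\la$ be the Fourier multipliers with symbols $\sum_j\chi(\xi/m_j\la)\pi_j$ and $\sum_jq_\la(\xi/m_j)\pi_j$. With $f_\la=Q_\la u$, we have
\[
u=P_{\le\mu}u+2\re\sum_{\la>\mu}f_\la.
\]
Every component of $f_\la$ moves to the left with speed close to $3\la^2$. To express this we use the kernel $\theta_\la(x)=\pi^{-1}\ka\la\LR{\ka\la x}^{-2}$.

\begin{lem}\label{transport}
Let $g\in C^1_tH^\I_x$ be $\C^n$ valued, with $\pi_j\widehat g$ supported in $\{|\xi/m_j-\la|\le3\ka\la\}$ for each $j$. Suppose that
\[
g_t+Dg_{xxx}+ag_x+\tfrac12a_xg=G,
\]
where $a(t,x)$ is a smooth real symmetric matrix with $|a|\le\ka\la^2$. Then $r=\theta_\la*|g|^2$ satisfies $|g|^2\le C_0r$ and
\[
r_t=J_x+\Gamma,\qquad |J-3\la^2r|\le C_0\ka\la^2r,\qquad \Gamma=2\theta_\la*\re(\bar g\cdot G),
\]
where $C_0$ depends only on $D$.
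\end{lem}

\begin{proof}
A direct calculation gives the identity with
\[
J=\theta_\la*(3Dg_x\cdot\bar g_x-ag\cdot\bar g)-\theta_\la''*(Dg\cdot\bar g).
\]
Put $\beta=\ka\la$. The function $e^{-im_j\la x}\pi_jg$ is reproduced by convolution with $\beta k(\beta\,\cdot)$, for a Schwartz function $k$ depending only on $D$. The Schwarz inequality gives $|g|^2\le Cr$ and
\[
\theta_\la*|(\p_x-im_j\la)\pi_jg|^2\le C\beta^2r.
\]
Since $d_jm_j^2=1$ and $|\theta_\la''|\le6\beta^2\theta_\la$, the bound for $J$ follows.
\end{proof}

Fix an integer $n_0\ge C_0+1$ and put $n_1=n_0+6$. Then fix $\ka$ so that $n_1\ka$ is sufficiently small, depending only on $D$. If $(r_1,J_1)$ and $(r_2,J_2)$ come from Lemma \ref{transport} at frequencies $\la<\nu$ with $\dist(\la,\nu)\ge n_0$, then
\begin{equation}\label{sep}
r_1J_2-J_1r_2\ge\big(3(1-e^{-2n_0\ka})-2C_0\ka\big)\nu^2r_1r_2\ge\ka\nu^2r_1r_2.
\end{equation}

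\begin{defn}
We say that $(H_N)$ holds at time $t$ if
\[
\|u(t)\|_{L^\I}\le N\qquad\text{and}\qquad\|f_\la(t)\|_{[\la^2]}\le(N/\la)^s\quad\text{for all }\la\ge N.
\]
\end{defn}

In the next lemma and in Section 3, $u\in C([0,t_1];H^\I)$ solves \eqref{KDV}, $t_1\le T$, and $(H_N)$ holds on $[0,t_1]$ for some $N\ge1$. Implicit constants may depend on $D,F,s,T$ and $\|u_0\|_{W^{s+1,\I}}$, but not on $N$. They are at most $Ce^{CT}$. Indeed, $T$ enters only through the Gronwall inequality in the next proof, and all later constants are polynomial in the constant obtained there.

\begin{lem}\label{energy}
On $[0,t_1]$ we have
\begin{gather}
\sup_{x_0}\int\phi_{N^2}(|u|^2+|u|^3+|u_x|^2)\,dx\lec N^2,\label{en1}\\
\|u\|_{[N]}^2\lec N,\qquad \|u\|_{L^\I}\lec N^{3/4}.\label{en2}
\end{gather}
\end{lem}

\begin{proof}
Put $R=N^2$ and $\phi=\phi_R$. Let $X(t)$ be the left-hand side of \eqref{en1}, and let $Z(t)=\int_0^tX$. The local conservation of mass reads
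\begin{equation}\label{mass}
(|u|^2)_t=\big(3Du_x\cdot u_x-(Du\cdot u)_{xx}-2u\cdot\nabla F(u)+2F(u)\big)_x.
\end{equation}
Hence, for bounded $\psi$ with $|\psi'|+|\psi'''|\lec\ell^{-1}\phi$,
\begin{equation}\label{test}
\int\psi|u(t)|^2\le\int\psi|u_0|^2+C\ell^{-1}Z(t).
\end{equation}

We first limit the concentration of mass. Fix $t$ and put $M_k=\int_k^{k+1}|u(t)|^2$, so that $M_k\le R$ by $(H_N)$. Let $M_*$ be a large constant. For $M_*\le M\le R$, put $E_M=\{k:M_k\ge M\}$ and $\ell=M/M_*$. Choose $0\le\psi_0\le1$ equal to one on $\bigcup_{k\in E_M}[k,k+1]$, supported within distance $2\ell$ of this set, with $|\p_x^j\psi_0|\lec\ell^{-j}$. For $\psi=\phi\psi_0$,
\[
\int\psi|u_0|^2\lec\ell\sum_{k\in E_M}\phi(k)\le M_*^{-1}\sum_{k\in E_M}\phi(k)M_k\lec M_*^{-1}\int\psi|u(t)|^2.
\]
If $M_*$ is large in terms of $\|u_0\|_{L^\I}$, this term is absorbed in \eqref{test}, and we get $\sum_{k\in E_M}\phi(k)M_k\lec Z/M$. Summing over $M=2^jM_*$, we obtain
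\begin{equation}\label{conc}
\sum_k\phi(k)M_k^{5/3}\lec R+Z.
\end{equation}
The Gagliardo-Nirenberg and Young inequalities give, for every $\e>0$,
\begin{equation}\label{GN}
\int_k^{k+1}(|u|^2+|u|^3)\le\e\int_k^{k+1}|u_x|^2+C_\e(1+M_k^{5/3}).
\end{equation}

Next put $e=\frac12Du_x\cdot u_x-F(u)$ and $Y=Du_{xx}+\nabla F(u)$. Then $e_t=(\frac12|Y|^2-Du_x\cdot Y_x)_x$, so
\[
\frac d{dt}\int\phi e=-\int\phi'\big(Du_{xx}\cdot Y+\tfrac12|Y|^2\big)-\int\phi''Du_x\cdot Y.
\]
By $(H_N)$ and $s\ge3$, we have $|\nabla F(u)|\lec N|u|$ and
\[
\|u_{xx}\|_{[R]}\lec N\|u_x\|_{[R]}+\sum_{\la>N}\la^2(N/\la)^s\lec NX^{1/2}+N^2.
\]
Therefore $|\frac d{dt}\int\phi e|\lec X+R$, and $\int\phi e(t)\lec R+Z(t)$. Together with \eqref{conc} and \eqref{GN}, this yields $X\le C(1+T)R+CZ$ with $C$ independent of $T$. The Gronwall inequality gives \eqref{en1}.

Now \eqref{test} with $\psi=\phi_N$ and $\ell=N$ gives $\|u\|_{[N]}^2\lec N$. Finally,
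\[
\|u\|_{L^\I}^2\lec\|u\|_{[1]}^2+\|u\|_{[1]}\|u_x\|_{[1]}\lec N^{3/2}.\qedhere
\]
\end{proof}

The last lemma of this section is used for differences of solutions.

\begin{lem}\label{stab}
Let $l\ge2$. Suppose that $w\in L^\I([0,T];W^{l,\I})$ is $\R^n$ valued and satisfies
\[
w_t+Dw_{xxx}+(bw)_x=G,
\]
where $G$ is bounded and $b\in L^\I([0,T];W^{1,\I})$ is real symmetric. Then, for $R\ge1$,
\begin{equation}\label{st1}
\int\phi_R|w(t)|^2\le C\Big(\int\phi_R|w(0)|^2+R\|G\|_{L^\I_{t,x}}^2+R^{1-l}\Big).
\end{equation}
With $\delta=\|w(0)\|_{L^\I}+\|G\|_{L^\I_{t,x}}$ and $0\le j<l$, we also have
\begin{equation}\label{st2}
\|w(t)\|_{W^{j,\I}}\le C\delta^{\frac{l-1}l\cdot\frac{l-j}{l+1/2}}.
\end{equation}
Here $C$ depends only on $D,l,T$ and bounds for the above norms of $w$ and $b$.
\end{lem}

\begin{proof}
Put $y=\int\phi_R|w|^2$. Integration by parts, justified by mollification in $x$, gives
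\[
y'\le C\Big(y+R\|G\|_{L^\I}^2+R^{-1}\int\phi_R|w_x|^2\Big).
\]
Splitting $w$ at frequency $R^{1/2}$, we get $\int\phi_R|w_x|^2\le C(Ry+R^{2-l})$. This proves \eqref{st1}. For $0<\delta\le1$, the choice $R=\delta^{-2/l}$ gives $\|w\|_{[1]}\le C\delta^{1-1/l}$, and \eqref{st2} follows by interpolation with $W^{l,\I}$. For $\delta=0$ let $R\to\I$. The case $\delta>1$ is trivial.
\end{proof}

\section{Proof of the bilinear estimate}

Let $0<\tau\le1$. In this section $N\ge\tau^{-2}$, and $N$ exceeds a sufficiently large constant of the size $Ce^{CT}$. Implicit constants do not depend on $\tau$. Put
\[
(c_\la,R_\la,\tau_\la)=
\begin{cases}
(N/\la,\ N^2,\ \tau\la^2/N^2),&\la\le N,\\
((N/\la)^s,\ \la^2,\ \tau),&\la\ge N.
\end{cases}
\]
From Lemma \ref{energy} and $(H_N)$,
\begin{equation}\label{env}
\|f_\la\|_{[R_\la]}\lec c_\la,\qquad\sum_{\nu\gec\la}c_\nu\lec c_\la,\qquad\tau_\la c_\la^2\le\tau.
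\end{equation}

\begin{defn}
A $\la$-box is a product of intervals $I\times K$ with $I\subset[0,t_1]$, $|I|\le\tau_\la$ and $|K|=R_\la$. We write $\|w\|_{p,\la}$ for the supremum of $\|w\|_{L^p(I\times K)}$ over all $\la$-boxes.
\end{defn}

These norms are invariant under translations in $x$. Moreover $\|w\|_{p,\la}\lec\|w\|_{p,\nu}$ whenever $\nu\gec\la$.

Given $\la\ge1$, let $\mu$ be the largest element of $\La$ not exceeding $\ka^2\la$. Put
\begin{gather*}
v=P_{\le\mu}u,\qquad h=u-v,\qquad\si_\la=\theta_\la*|f_\la|^2,\qquad\rho_\la=1+\theta_\la*|u|^2,\\
U_\la^2=\sum_{\ka\la\le\nu\le\la/\ka}\si_\nu,\qquad W_\la=\rho_\la^{1/2}U_\la+\theta_\la*|h|^2.
\end{gather*}
We omit the subscript $\la$ when there is no ambiguity. By \eqref{env}, $\|h\|_{[R_\la]}+\|U\|_{[R_\la]}\lec c_\la$.

Any function $r=\theta_\la*|w|^2$ satisfies
\begin{equation}\label{mod}
r(x+y)\lec\LR{\la y}^2r(x),\qquad\theta_\la*r\lec r,\qquad\|r\|_{L^\I}\lec\la\|w\|_{[1]}^2.
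\end{equation}
We say that a multilinear Fourier multiplier has order $k$ if its symbol is $\la^kb(\xi_1/\la,\xi_2/\la,\dots)$ for a fixed $b\in C_0^\I$. Its kernel decays rapidly on the scale $\la^{-1}$. Thus, if its arguments are dominated by products of powers of functions as in \eqref{mod}, its value is dominated pointwise by $\la^k$ times the product of these majorants.

Let $\Pi$ be a smooth scalar multiplier of order zero which equals one for $\frac\la2\min m_j\le|\xi|\le2\la\max m_j$ and vanishes outside $\frac\la3\min m_j\le|\xi|\le3\la\max m_j$. Since $\ka$ is small,
\begin{equation}\label{para}
\Pi\cN=\Pi\big((L+S(v))h\big)_x+\tfrac12\Pi(S(h)h)_x.
\end{equation}
In the first term, $h$ may be replaced by $u$ or by $2\re\sum_{\ka\la\le\nu\le\la/\ka}f_\nu$. Consequently,
\begin{equation}\label{pt}
\begin{gathered}
|\Pi u|\lec U,\qquad U+|v|+\la^{-1}|v_x|\lec\rho^{1/2}\lec N^{3/4},\\
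|P_{\le\mu}\cN|\lec\la\rho,\qquad|\Pi\cN|\lec\la W,\qquad\|\Pi\cN\|_{[R_\la]}\lec\la N^{3/4}c_\la.
\end{gathered}
\end{equation}

The remainders in our normal forms will be controlled by the next lemma.

\begin{lem}\label{Wlem}
For $\la\ge1$, we have $\|W_\la\|_{2,\la}^2\lec\tau\la c_\la^2$.
\end{lem}

\begin{proof}
By \eqref{mod} and \eqref{env}, $\|\theta_\la*|h|^2\|_{2,\la}^2\lec\tau_\la\la c_\la^4\le\tau\la c_\la^2$. Since $\rho_\la\sim\rho_\nu$ for $\nu\sim\la$, it remains to show
\begin{equation}\label{rs}
\|\rho_\la\si_\la\|_{1,\la}\lec\tau\la c_\la^2\qquad(\la\ge\ka).
\end{equation}
For $\la\le N^{1/2}$, this follows from $\rho\lec N^{3/2}$ and $\tau_\la N^{3/2}\le\tau\la$.

Let $\la>N^{1/2}$. By \eqref{mass}, \eqref{en1} and $|\theta_\la''|\le6\ka^2\la^2\theta_\la$, we have $\rho_t=A_x$ with $|A|\le\la^2\rho+C\la N^2$. Put
\[
\Psi(t,x)=\int_0^\I e^{-y/N}\rho(t,x-y)\,dy.
\]
Then $0\le\Psi\lec N$ by \eqref{en2}, $\Psi_x=\rho-\Psi/N$, and
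\[
\Psi_t=A-\frac1N\int_0^\I e^{-y/N}A(t,x-y)\,dy\le\la^2\rho+C(\la^2+\la N^2).
\]
Lemma \ref{transport} with $g=f_\la$, $a=0$ and $G=-Q_\la\cN$ gives $\si_t=J_x+\Gamma$ with $2\la^2\si\le J\le4\la^2\si$. For $\phi=\phi_{R_\la}$, we have $\int\phi|\Gamma|\lec\la N^{3/4}c_\la^2$ by \eqref{pt}. Therefore
\[
\frac d{dt}\int\phi\Psi\si\le-\la^2\int\phi\rho\si+C(\la^2+\la N^2)c_\la^2.
\]
Integrating in time, we obtain
\[
\|\rho\si\|_{1,\la}\lec\big(N\la^{-2}+\tau_\la+\tau_\la N^2/\la\big)c_\la^2.
\]
Each term in the parentheses is at most $\tau\la$. For the first one we use $N\la^{-3}\le N^{-1/2}\le\tau$.
\end{proof}

We now classify the interactions. Let $\la\ge N^{2/5}$, and write $f^+=f$, $f^-=\bar f$. The function $H=-\frac12Q_\la(S(h)h)_x$ is the sum of the terms
\begin{equation}\label{terms}
-\tfrac12Q_\la\big(S(f_{\la_1}^\pm)f_{\la_2}^\pm\big)_x,\qquad\la_1,\la_2>\mu,
\end{equation}
with independent signs. We split $H=H_1+H_2+H_3$ as follows:
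\begin{itemize}
\item $H_1$ contains the terms in which two of $\la,\la_1,\la_2$ have distance at least $n_1$;
\item $H_3$ contains those in which $\dist(\la,\la_1)\le3$ and $\dist(\la,\la_2)\le3$;
\item $H_2$ contains the rest.
\end{itemize}
We have $|H|\lec\la\theta_\la*|h|^2$ and $|H_2|+|H_3|\lec\la U^2$. Hence $H_1,H_2,H_3$ are all $O(\la W)$.

In $H_2$ and $H_3$, three interacting frequencies have the form $\pm m_j\z$ with $\z=\la(1+O(n_1\ka))$. There are only finitely many $m_j$, and $n_1\ka$ is small. So, after renaming the three waves, we must have
\begin{equation}\label{deg}
m_j=m_k+m_l,\qquad m_j\z_1=m_k\z_2+m_l\z_3.
\end{equation}
Then $\z_1$ lies between $\z_2$ and $\z_3$. For any smooth $\varphi$,
\begin{equation}\label{dd}
m_k\varphi(\z_2)+m_l\varphi(\z_3)-m_j\varphi(\z_1)=\frac{m_km_l}{m_j}(\z_2-\z_3)^2\,\varphi[\z_1,\z_2,\z_3],
\end{equation}
where the second divided difference $\varphi[\z_1,\z_2,\z_3]$ is a smooth function. A linear wave in the range of $\pi_j$ with frequency $m_j\z$ has time frequency $m_j\z^3$. Under \eqref{deg}, the resonance function is thus
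\begin{equation}\label{Om}
\Omega:=m_k\z_2^3+m_l\z_3^3-m_j\z_1^3=\frac{m_km_l}{m_j}(\z_2-\z_3)^2(\z_1+\z_2+\z_3).
\end{equation}

\begin{lem}\label{NF1}
Let $\la\ge N^{2/5}$. There is a function $B_\la$ such that $g_\la=f_\la+B_\la$ satisfies the assumptions of Lemma \ref{transport} with $G=H_1+H_3+E$, where
\[
|B_\la|\lec\la^{-2}\rho^{1/2}U,\qquad|E|\lec\la^{-1}\rho^{1/2}W.
\]
In particular, $|g_\la|\lec U$ and $|G|\lec\la W$.
\end{lem}

\begin{proof}
Put $a=\sum_j\pi_j(L+S(v))\pi_j$. It is symmetric, and $|a|\le CN^{3/4}\le\ka\la^2$ because $\la^2\ge N^{4/5}$ and $N$ is large. By \eqref{para},
\begin{gather*}
f_t+Df_{xxx}+af_x+\tfrac12a_xf=H-\mathcal M,\\
\mathcal M=Q_\la\big((L+S(v))u\big)_x-af_x-\tfrac12a_xf.
\end{gather*}
Let $\eta$ be the frequency of $\pi_kv$ and $\xi$ that of $\pi_lu$. The bilinear part of $\mathcal M$ acts on $\pi_jS(\pi_kv)\pi_lu$ with the symbol $ip(\eta,\xi)$, where
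\[
p=(\xi+\eta)q_\la\big((\xi+\eta)/m_j\big)-\delta_{jl}(\xi+\eta/2)q_\la(\xi/m_j).
\]
The linear part acts on $\pi_jL\pi_lu$ with the symbol $ip(0,\xi)$. Only the region $|\eta|\le4\ka^2\la\max m_k$, $\xi=m_j\la(1+O(\ka))$ is relevant. Put
\[
\Omega_0=d_j(\xi+\eta)^3-d_l\xi^3-d_k\eta^3.
\]
If $j\ne l$, then $|\Omega_0|\sim\la^3$ in this region. If $j=l$, then $p(0,\xi)=0$ and
\[
\Omega_0/\eta=d_j(3\xi^2+3\xi\eta+\eta^2)-d_k\eta^2\sim\la^2.
\]
In both cases $-p/\Omega_0$ is smooth. After a cutoff in $\eta$ and summation over $j,k,l$, it defines a bilinear multiplier $B_1(v,u)$ of order $-2$. In the same way, the symbols $-p(0,\xi)/\Omega_0(0,\xi)$ with $j\ne l$ define a multiplier $B_0u$ of order $-2$. By construction,
\[
(\p_t+D\p_x^3)\big(B_0u+B_1(v,u)\big)=\mathcal M-B_0\cN-B_1(P_{\le\mu}\cN,u)-B_1(v,\cN).
\]

In each term of $H_2$, one of $\la_1,\la_2$ has distance at least four from $\la$. Hence $|\z_2-\z_3|\gec\la$, and $\Omega\gec\la^3$ by \eqref{Om}. Dividing the symbol of $H_2$ by the resonance function, we obtain a bilinear multiplier $B_2$ of order $-2$ with
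\[
(\p_t+D\p_x^3)B_2(u,u)=-H_2-B_2(\cN,u)-B_2(u,\cN).
\]

Put $B_\la=B_0u+B_1(v,u)+B_2(u,u)$. The support condition in Lemma \ref{transport} is clear from the symbols. The equation holds with
\begin{align*}
E={}&(a\p_x+\tfrac12a_x)B_\la-B_0\cN-B_1(P_{\le\mu}\cN,u)-B_1(v,\cN)\\
&-B_2(\cN,u)-B_2(u,\cN).
\end{align*}
We may insert $\Pi$ in every argument except the first one of $B_1$. The bounds then follow from \eqref{pt}.
\end{proof}

The term $H_3$ is neither transversal nor nonresonant. It is removed by a cancellation in the density, which occurs because $f_\la$ collects all the components with a given velocity. Put
\[
V_\la^2=\sum_{\dist(\nu,\la)\le3}\si_\nu,\qquad\e_\la=\la^{-3/2}c_\la.
\]
Note that $\e_\la\le1$ for $\la\ge N^{2/5}$.

\begin{lem}\label{NF2}
Let $\la\ge N^{2/5}$. There are real functions $\gamma_\la$ and $\iota_\la$ such that
\begin{gather*}
2\theta_\la*\re(\bar f_\la\cdot H_3)=\p_t\gamma_\la+\p_x\iota_\la+O(\la^{-1}\theta_\la*W^2),\\
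|\gamma_\la|+\la^{-2}|\iota_\la|\lec\e_\la V_\la^2.
\end{gather*}
\end{lem}

\begin{proof}
Put $z=\sum_{\dist(\nu,\la)\le3}f_\nu$ and $w=z+\bar z$. Then $|z|\lec V$, $f_\la=Q_\la w$, and
\begin{equation}\label{cub}
2\re(\bar f_\la\cdot H_3)=-\re\big(\overline{Q_\la w}\cdot Q_\la(S(w)w)_x\big).
\end{equation}
For each ordered triple with $m_j=m_k+m_l$, let $\mathcal T[b]$ be the multiplier with symbol $b(\z_1,\z_2,\z_3)$ applied to $\overline{\pi_jz}\cdot S(\pi_kz)\pi_lz$. Here $m_j\z_1$, $m_k\z_2$, $m_l\z_3$ are the frequencies of $\pi_jz$, $\pi_kz$, $\pi_lz$. The total frequency is
\[
\eta=m_k\z_2+m_l\z_3-m_j\z_1.
\]
By \eqref{deg}, only such products and their conjugates occur in \eqref{cub}. Collecting the three choices of the output wave and using the symmetry of $S$, we see that \eqref{cub} equals $\re\sum_{j,k,l}\mathcal T[i\Sigma]$, where
\begin{gather*}
\Sigma=m_k\z_2'q_\la(\z_2')q_\la(\z_2)+m_l\z_3'q_\la(\z_3')q_\la(\z_3)-m_j\z_1'q_\la(\z_1')q_\la(\z_1),\\
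\z_1'=\z_1+\eta/m_j,\qquad\z_2'=\z_2-\eta/m_k,\qquad\z_3'=\z_3-\eta/m_l.
\end{gather*}
Put $\varphi(\z)=\z q_\la(\z)^2$ and $b_1=\varphi[\z_1,\z_2,\z_3]/(\z_1+\z_2+\z_3)$. Define $\Omega$ on $(0,\I)^3$ by the first expression in \eqref{Om}. By \eqref{dd} and \eqref{Om}, $\Sigma-\Omega b_1$ vanishes on the plane $\eta=0$. Hence
\[
\Sigma=\Omega b_1+\eta b_2
\]
with $b_2$ smooth on $(0,\I)^3$. After a cutoff equal to one on the spectrum of $z$, the symbols $b_1$ and $b_2$ have orders $-2$ and $0$.

We have $\mathcal T[i\eta b_2]=\p_x\mathcal T[b_2]$. Moreover, $\mathcal T[i\Omega b_1]-\p_t\mathcal T[b_1]$ consists of three terms, in which one factor $z$ of $\mathcal T[b_1]$ is replaced by $\sum_{\dist(\nu,\la)\le3}Q_\nu\cN$. By \eqref{pt} these are $O(\la^{-1}U^2W)$, hence $O(\la^{-1}W^2)$. We take
\[
\gamma_\la=\theta_\la*\re\sum\mathcal T[b_1],\qquad\iota_\la=\theta_\la*\re\sum\mathcal T[b_2].
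\]
Their bound follows from $\theta_\la*V^3\lec\la^{1/2}c_\la V^2$, which is a consequence of \eqref{mod}.
\end{proof}

For $1\le\la<N^{2/5}$ no correction is needed. There we put $g_\la=f_\la$, $a=0$, $G=-Q_\la\cN$, and we set $B_\la$, $\gamma_\la$, $\iota_\la$, $\e_\la$, $V_\la$ equal to zero. For every $\la\ge1$, let $(r_\la,J_\la,\Gamma_\la)$ be given by Lemma \ref{transport} applied to $g_\la$, and put
\[
\ti r_\la=r_\la-\gamma_\la,\qquad\ti J_\la=J_\la+\iota_\la,\qquad\ti\Gamma_\la=\p_t\ti r_\la-\p_x\ti J_\la.
\]

\begin{prop}\label{bilinear}
If $1\le\la<\nu$ and $\dist(\la,\nu)\ge n_1$, then
\begin{equation}\label{BE}
\|(r_\la r_\nu)^{1/2}\|_{2,\la}\lec\la^{-1}c_\la c_\nu.
\end{equation}
Moreover, $\|\ti\Gamma_\la\|_{1,\la}\lec\tau^{1/2}c_\la^2$ for all $\la\ge1$.
\end{prop}

\begin{proof}
Let $\cB$ be the best constant in \eqref{BE}. It is finite, because the left-hand side is $O(\|r_\la\|_{L^\I}^{1/2}c_\nu)$ and $\|r_\la\|_{L^\I}$ decays faster than any power of $\la$ for $u\in C([0,t_1];H^\I)$.

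First, we prove
\begin{equation}\label{source}
\|\ti\Gamma_\la\|_{1,\la}\lec\tau^{1/2}(1+\cB)c_\la^2.
\end{equation}
If $\la<N^{2/5}$, Lemma \ref{Wlem} gives
\[
\|\ti\Gamma_\la\|_{1,\la}\lec\la\|UW\|_{1,\la}\lec\la^{3/2}(\tau_\la\tau)^{1/2}c_\la^2=\tau\la^{5/2}N^{-1}c_\la^2\le\tau c_\la^2.
\]
Let $\la\ge N^{2/5}$. We have $|g_\la||E|+|B_\la||H_3|\lec\la^{-1}W^2$. So Lemmas \ref{Wlem}, \ref{NF1} and \ref{NF2} give
\[
\|\ti\Gamma_\la\|_{1,\la}\lec\|\bar g_\la\cdot H_1\|_{1,\la}+\tau c_\la^2.
\]
A term \eqref{terms} vanishes unless $\la_1\sim\la_2\gec\la$. Also $\la_1,\la_2>\mu\ge1$, since $N$ is large. We use $|g_\la|\lec r_\la^{1/2}$ and \eqref{mod} to dispose of the kernel of $Q_\la\p_x$. The contribution of the term is then bounded by
\[
\la\big\|r_\la^{1/2}|f_{\la_1}||f_{\la_2}|\big\|_{1,\la}\lec A_1+A_2,
\]
where
\begin{align*}
A_1&=\la\|(r_\la r_{\la_1}r_{\la_2})^{1/2}\|_{1,\la},\\
A_2&=\la\big\|r_\la^{1/2}(|B_{\la_1}|U_{\la_2}+U_{\la_1}|B_{\la_2}|)\big\|_{1,\la}.
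\end{align*}
For a term of $H_1$, two of the three frequencies have distance at least $n_1$, and both are $\gec\la$. In $A_1$ we apply the definition of $\cB$ to this pair, and \eqref{env} to the third factor. This gives
\[
A_1\lec\cB\,\tau_\la^{1/2}c_\la c_{\la_1}^2.
\]
In $A_2$ we use $\|r_\la\|_{L^\I}\lec\la c_\la^2$. We also use $\|B_\nu\|_{2,\nu}\lec\nu^{-3/2}c_\nu$, which follows from Lemmas \ref{Wlem} and \ref{NF1}. This gives
\[
A_2\lec\la^{3/2}c_\la\cdot\la_1^{-3/2}c_{\la_1}\cdot\tau_\la^{1/2}c_{\la_1}\lec\tau_\la^{1/2}c_\la c_{\la_1}^2.
\]
Summing over $\la_1\sim\la_2\gec\la$ by \eqref{env}, we obtain \eqref{source}.

Next, we set up the interaction functional. Let $1\le\la<\nu$ and $|I|\le\tau_\la$. Put $\psi_1=\phi_{R_\la}$ and $\psi_2=\phi_{R_\nu}$, with a common center. Suppose that $\p_tr_k=\p_xJ_k+\Gamma_k$ for $k=1,2$, and that
\[
|r_1|+\la^{-2}|J_1|\lec U_\la^2,\qquad|r_2|+\nu^{-2}|J_2|\lec U_\nu^2.
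\]
Differentiate
\[
\iint_{x<y}(\psi_1r_1)(t,x)\,(\psi_2r_2)(t,y)\,dx\,dy
\]
in $t$ and integrate over $I$. The endpoint terms are $O(c_\la^2c_\nu^2)$. So are the terms containing $\p_x\psi_k$, because $\la^2\le R_\la$ and $\nu^2\le R_\nu$. Thus
\begin{equation}\label{inter}
\begin{split}
&\Big|\int_I\!\int\psi_1\psi_2(r_1J_2-J_1r_2)\,dx\,dt\Big|\\
&\qquad\lec c_\la^2c_\nu^2+c_\nu^2\|\psi_1\Gamma_1\|_{L^1(I\times\R)}+c_\la^2\|\psi_2\Gamma_2\|_{L^1(I\times\R)}.
\end{split}
\end{equation}

We apply this first to $r_1\in\{\si_\la,r_\la\}$ and $r_2\in\{\si_\nu,r_\nu\}$ with $\dist(\la,\nu)\ge n_0$. In either case $|\Gamma_2|\lec\nu\theta_\nu*(U_\nu W_\nu)$. By Lemma \ref{Wlem} and $|I|\le\tau_\la$,
\[
\|\psi_2\Gamma_2\|_{L^1(I\times\R)}\lec\nu^{3/2}\tau_\la^{1/2}c_\nu^2.
\]
The same bound with $\nu$ replaced by $\la$ holds for $\psi_1\Gamma_1$. From \eqref{sep} and \eqref{inter}, we get the rough estimate
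\begin{equation}\label{rough}
\nu^2\|r_1r_2\|_{1,\la}\lec(1+\nu^{3/2}\tau_\la^{1/2})c_\la^2c_\nu^2.
\end{equation}

Finally, let $\dist(\la,\nu)\ge n_1$, and apply \eqref{inter} to $\ti r_\la$ and $\ti r_\nu$. By \eqref{source}, the right-hand side is $O((1+\cB)c_\la^2c_\nu^2)$. By \eqref{sep} and Lemma \ref{NF2},
\[
\ti r_\la\ti J_\nu-\ti J_\la\ti r_\nu\ge\ka\nu^2r_\la r_\nu-C\nu^2(\e_\la+\e_\nu)(r_\la+V_\la^2)(r_\nu+V_\nu^2).
\]
Since $n_1=n_0+6$, the estimate \eqref{rough} applies to each product in the last term. Furthermore,
\[
(\e_\la+\e_\nu)(1+\nu^{3/2}\tau_\la^{1/2})\lec1+(\nu/\la)^{3/2}c_\la\tau_\la^{1/2}\lec(\nu/\la)^{3/2}.
\]
Therefore
\[
\nu^2\|r_\la r_\nu\|_{1,\la}\lec\big(\cB+(\nu/\la)^{3/2}\big)c_\la^2c_\nu^2.
\]
Multiplying by $(\la/\nu)^2$ and taking the supremum, we obtain $\cB^2\lec1+\cB$. Hence $\cB\lec1$, and \eqref{source} gives the second assertion.
\end{proof}

\begin{cor}\label{step}
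There is a constant $C_1$, independent of $N$ and $\tau$, such that
\[
\|f_\la(t)\|_{[\la^2]}\le C_1\big(\|f_\la(t_0)\|_{[\la^2]}+\tau^{1/4}(N/\la)^s\big)
\]
for all $\la\ge N$ and $0\le t_0\le t\le\min\{t_0+\tau,t_1\}$.
\end{cor}

\begin{proof}
Integrate $\p_t\ti r_\la=\p_x\ti J_\la+\ti\Gamma_\la$ against $\phi_{\la^2}$ and use Proposition \ref{bilinear}. We get
\[
\|g_\la(t)\|_{[\la^2]}^2\lec\|g_\la(t_0)\|_{[\la^2]}^2+(\tau^{1/2}+\e_\la)c_\la^2.
\]
The claim follows, since $\e_\la\le N^{-3/2}$, $\|B_\la\|_{[\la^2]}\lec N^{-5/4}c_\la$ and $N\ge\tau^{-2}$.
\end{proof}

\section{Well-posedness results}

\begin{proof}[Proof of Proposition \ref{apriori}]
The equation is invariant under $(t,x)\mapsto(-t,-x)$, so we consider $t\ge0$. The matrix $L+S(u)$ is symmetric and $D\p_x^3$ is skew-adjoint. Hence the classical energy method (\cite{BS}, \cite{Ka}) gives a maximal solution $u\in C([0,T^*);H^\I)$, and $\|u_x\|_{L^\I}$ is unbounded on $[0,T^*)$ if $T^*<\I$.

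Fix $T>0$. Choose $\tau\le1$ and $\Theta\in\La$, $\Theta\ge2$, such that
\[
C_1\tau^{1/4}\le1/4,\qquad C_1\Theta^{-s}\le1/4.
\]
We have
\[
\|f_\la(0)\|_{[\la^2]}\le\la\|f_\la(0)\|_{L^\I}\lec\la^{-s}.
\]
So we can choose $N_0$ such that $(H_{N_0})$ holds at $t=0$. We also take $N_0$ so large that, for $N\ge N_0$, Section 3 applies and \eqref{en2} implies $\|u\|_{L^\I}\le N/2$.

We claim that $(H_{N_0\Theta^k})$ holds on $[0,k\tau]\cap[0,T]\cap[0,T^*)$ for all $k\ge0$. Assume this for some $k$ with $t_0=k\tau<\min\{T,T^*\}$, and put $N=N_0\Theta^{k+1}$. Then $(H_N)$ holds on $[0,t_0]$, and
\[
\|f_\la(t_0)\|_{[\la^2]}\le\Theta^{-s}(N/\la)^s\qquad(\la\ge N).
\]
Suppose that $(H_N)$ holds on $[0,t_1]$, where $t_0\le t_1\le\min\{t_0+\tau,T\}$ and $t_1<T^*$. By Lemma \ref{energy} and Corollary \ref{step}, on $[t_0,t_1]$ we have
\[
\|u\|_{L^\I}\le N/2,\qquad\sup_{\la\ge N}(\la/N)^s\|f_\la\|_{[\la^2]}\le1/2.
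\]
Both quantities are continuous in $t$, because $u$ is continuous in $H^s$. A continuity argument proves the claim for $k+1$.

Thus $(H_N)$ holds on $[0,T]\cap[0,T^*)$ with $N\le N_0\Theta^{1+T/\tau}$. The numbers $N_0$, $\Theta$ and $\tau^{-1}$ can be taken below $Ce^{CT}$, so $N\le\exp(Ce^{CT})$. By the Bernstein inequality,
\[
\|u\|_{W^{s-1,\I}}\lec N^s+\sum_{\la>N}\la^{s-1/2}(N/\la)^s\lec N^s.
\]
This shows that $T^*>T$, and it proves \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The difference of two solutions $u$ and $\ti u$ satisfies the equation in Lemma \ref{stab} with $b=L+\frac12S(u+\ti u)$ and $G=0$. Uniqueness follows from \eqref{st2} with $l=2$.

For existence, we cut off and mollify $u_0$. This gives data $u_{0,k}\in H^\I$ which are bounded in $W^{s+1,\I}$ and converge to $u_0$ locally uniformly. By Proposition \ref{apriori}, the solutions $u_k$ satisfy \eqref{growth} uniformly in $k$. By \eqref{st1} with $l=2$,
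\[
\limsup_{k,k'\to\I}\ \sup_{|t|\le T}\int\phi_R|u_k-u_{k'}|^2\le C_TR^{-1}
\]
for every $R\ge1$. Hence $u_k$ converges in $C([-T,T];L^2_{loc})$ for every $T$. The limit $u$ satisfies \eqref{KDV} and \eqref{growth}. On bounded time intervals, $u$ is bounded in $W^{2,\I}$ and $u_t$ is the $x$ derivative of a bounded function. Mollification in $x$ then shows that $u\in C(\R;L^\I)$.

Finally, \eqref{holder} follows from \eqref{growth} and \eqref{st2} with $l=2$, $j=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply \eqref{holder} to $u_0$ and its translates. Every $\delta$-almost period of $u_0$ is then a $C_T\delta^{2/5}$-almost period of $u(t)$ for $|t|\le T$. This proves (i).

For (ii), let $u^y$ be the solution with data $\Phi_0(y+\omega x)$, where $y\in\T^d$, and put $\Phi(t,y)=u^y(t,0)$. By uniqueness, $u^y(t,x)=\Phi(t,y+\omega x)$. For $|t|\le T$, these solutions are bounded in every $W^{l,\I}$, uniformly in $y$.

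For $z\in\R^d$ with $|z|\le1$, write $\Delta_zu^y=u^{y+z}-u^y$. We show by induction on $k\ge1$ that
\begin{equation}\label{diff}
\sup_{y,\,|t|\le T}\|\Delta_z^ku^y(t)\|_{W^{j,\I}}\le C_{k,j,\e,T}|z|^{k-\e}
\end{equation}
for all $j\ge0$ and $\e>0$. By the Leibniz rule for differences, $w=\Delta_z^ku^y$ satisfies the equation in Lemma \ref{stab} with $b=L+\frac12S(u^y+u^{y+kz})$ and
\[
G=-\frac12\sum_{0<p<k}\binom kp\Big(S\big(\Delta_z^pu^{y+(k-p)z}\big)\Delta_z^{k-p}u^y\Big)_x.
\]
We have $\|w(0)\|_{L^\I}\le C|z|^k$. If $k=1$, then $G=0$. If $k>1$, the induction hypothesis gives $\|G\|_{L^\I}\le C|z|^{k-\e/2}$. Hence \eqref{st2} with $l$ large proves \eqref{diff}.

In particular, $\sup_y|\Delta_z^k\Phi(t,y)|\le C|z|^{k-1/2}$ for every $k$. By the characterization of H\"older spaces through differences, $\Phi(t)$ is bounded in $C^{k-1}(\T^d)$ for $|t|\le T$. Smoothness in $t$ follows from the equation
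\[
\Phi_t+D(\omega\cdot\nabla_y)^3\Phi+(\omega\cdot\nabla_y)\big(\nabla F(\Phi)\big)=0.\qedhere
\]
\end{proof}

\end{document}
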